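# The quantum group at a root of unity and nilpotent singular support

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an almost simple group $\check G$ and a closed oriented surface $X$, we calculate the factorization homology $\int_X\mathrm{Rep}_q(\check G)$ at almost all roots of unity satisfying the usual parity and coprimality conditions. Up to twisting by a gerbe, it is the category of ind-coherent sheaves with nilpotent singular support on the stack of $\check G$-local systems. Thus the Arinkin–Gaitsgory correction, which is imposed by hand at $q=1$, is produced by the quantum group itself. This determines the spectral side of a conjecture of Ben-Zvi and Nadler at these levels.

## Introduction

Let $G$ be a complex reductive group, $X$ a smooth projective curve, and $q$ a level. Ben-Zvi and Nadler conjecture an equivalence (*cf.* [BZN18, Conjecture 4.27])
$$\int_X\mathrm{Rep}_q(\check G)\simeq \mathrm{Shv}_{\mathscr N,q}(\mathrm{Bun}_G).\tag{0.1}$$
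Chen and Zhao prove it for tori by calculating the left-hand side [CZ25]. We carry out this calculation for almost simple groups at roots of unity.

For nonabelian $G$, there is a well-known difficulty at $q=1$. The left-hand side is then $\mathrm{QCoh}(\mathrm{Loc}_{\check G})$, which is too small. The Betti Langlands equivalence requires the larger category $\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc}_{\check G})$ of Arinkin and Gaitsgory (*cf.* [AG15, GLC]). One might expect the same defect at every root of unity. We show that factorization homology supplies exactly the missing objects.

Let $\check G$ be almost simple, of any isogeny type. Call a root of unity $\zeta$ *admissible* if its order is odd, larger than the Coxeter number, prime to the determinant of the Cartan matrix, and prime to $3$ in type $G_2$. Let $\mathrm{Rep}_q(\check G)$ be the DG category whose compact objects are the bounded complexes of finite-dimensional modules over Lusztig's quantum group at $\zeta$.

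**Theorem.** *For all but finitely many admissible $\zeta$, the following holds for every closed connected oriented surface $X$. There is a $\mathbb G_m$-gerbe $\mathscr G$ on the derived stack $\mathrm{Loc}_{\check G}(X)$ and a $\mathrm{QCoh}(\mathrm{Loc}_{\check G}(X))$-linear equivalence*
$$\int_X\mathrm{Rep}_q(\check G)\simeq\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc}_{\check G}(X))_{\mathscr G}.\tag{0.2}$$
*For $\check G=\mathrm{SL}_2$, no admissible $\zeta$ is excluded.*

The gerbe is that of an explicit Azumaya algebra $\mathscr E$. Combining (0.2) with the Betti Langlands equivalence identifies $\int_X\mathrm{Rep}_q(\check G)$ with $\mathscr E$-modules in the *whole* untwisted automorphic category (*cf.* Corollary 3.4.2).

Earlier work at roots of unity concerns the quasi-coherent part of (0.2). Skein algebras are generically Azumaya over the character variety [BW16, FKL19, GJS]. The closest result is Kinnear's [Kin24]: in the setting of abelian categories, factorization homology is an invertible sheaf of categories over the character stack. Our Theorem 3.1.2 is a derived form of his theorem. To our knowledge, the appearance of nilpotent singular support is new, even for $\mathrm{SL}_2$. On the automorphic side, Bogdanova constructs a functor between the two sides of (0.1) [Bog26], and Park constructs the spectral action at levels of finite order [Par26].

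We do not prove (0.1) itself. We also do not bound the finite set of excluded $\zeta$, nor compute the Brauer class of $\mathscr G$ in positive genus.

### Contents of this note

The proof has three ingredients.

1. The unit of the Drinfeld center has a finite resolution by summands of free objects (§2.1). This controls the compact objects of factorization homology (§2.2).
2. The small quantum group is factorizable, so its factorization homology is invariant under surgery (§2.3). This produces $\mathscr G$ (§3.1).
3. Removing a disc from $X$ and filling it in again acts as a derived Hecke operator. The singular support of its kernel is the entire nilpotent cone, by the theorem of Ginzburg and Kumar (§3.3).

Resolutions as in (1) were introduced by Bichon [Bic13]. Their role here is modeled on the treatment of modular coefficients by Fargues and Scholze [FS21, §VIII.5].

## 1. Preparation

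This section fixes notation and lists the known results that we use. We work over $\mathbf C$. Gradings are cohomological, and "connective" means concentrated in degrees $\le0$. Outside §2.1, all functors are derived. A *thick* subcategory is one closed under shifts, cones and direct summands.

### 1.1. Factorization homology

**1.1.1.** Suppose that a monoidal DG category is generated by dualizable objects. If a functor between its module categories has a continuous right adjoint, then this adjoint is again a module functor. Such an adjunction is preserved by relative tensor products.

**1.1.2.** A ribbon category defines an $\mathbb E_\Sigma$-algebra for every oriented surface $\Sigma$ [SW01]. The functor $\int_\Sigma$ is symmetric monoidal and commutes with relative tensor products [CZ25, §1.1]. It satisfies excision [AF15].

For connected $\Sigma$ and an $\mathbb E_\Sigma$-algebra $\mathscr D$ in $\mathsf{DGCat}$, an embedded disc defines a functor $\mathrm{ins}_\Sigma:\mathscr D\to\int_\Sigma\mathscr D$. We denote its right adjoint by $\Gamma_\Sigma$.

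**1.1.3.** Let $H$ be a reductive group and $\mathrm{Loc}(\Sigma)$ the derived stack of $H$-local systems. Then $\int_\Sigma\mathrm{Rep}(H)\simeq\mathrm{QCoh}(\mathrm{Loc}(\Sigma))$, and this category is rigid and generated by perfect complexes [BFN10]. Hence, if $\mathscr D$ is a $\mathrm{Rep}(H)$-module in $\mathbb E_\Sigma$-algebras, then $\int_\Sigma\mathscr D$ is a $\mathrm{QCoh}(\mathrm{Loc}(\Sigma))$-module.

A local system $\sigma$ defines a morphism $\mathrm{Rep}(H)_\Sigma\to\mathsf{Vect}_\Sigma$ of commutative algebras in $\mathbb E_\Sigma$-algebras. Let $\mathscr D_\sigma$ be the base change of $\mathscr D$ along it. By §1.1.2, the fiber of $\int_\Sigma\mathscr D$ at $\sigma$ is
$$\Big(\int_\Sigma\mathscr D\Big)\otimes_{\mathrm{QCoh}(\mathrm{Loc}(\Sigma))}\mathsf{Vect}\simeq\int_\Sigma\mathscr D_\sigma.\tag{1.1}$$

### 1.2. The quantum group

**1.2.1.** Fix an admissible $\zeta$ of order $\ell$. Let $e$ be the determinant of the Cartan matrix, and let $\zeta^{1/e}$ be the $e$-th root of $\zeta$ of order $\ell$.

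Let $\mathsf C$ be the ribbon category of finite-dimensional modules over Lusztig's quantum group at $\zeta$, with weights in the weight lattice of $\check G$. Its level $q$ has quadratic form $\lambda\mapsto\zeta^{(\lambda,\lambda)}$, where short roots have square length $2$.

Let $\mathscr O_q$ be the bimodule of matrix coefficients. With the adjoint action, it becomes the coend $F=\int^{V}V^*\otimes V$. This is an algebra in $\mathrm{Ind}\,\mathsf C$, the reflection equation algebra.

Let $u$ be the small quantum group. We write $H$ for $\check G$ in its role as the target of the quantum Frobenius, $\mathfrak h$ for its Lie algebra, and $\mathcal N\subset\mathfrak h^*$ for the nilpotent cone.

**1.2.2.** We use the following facts.

1. The category $\mathsf C$ has enough projectives, and tilting modules generate $D^b(\mathsf C)$. Modules with a good filtration are closed under tensor product, and include $F$ and the tilting modules. We have $\mathrm{Ext}^{>0}(T,M)=0$ if $T$ is tilting and $M$ has a good filtration [APW91, Par94].
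2. Frobenius pullback $\mathrm{Fr}$ embeds the representations of $H$ in the Müger center of $\mathsf C$, with trivial twist. The de-equivariantization is the category of $u$-modules, and $u$ is a factorizable Hopf algebra [AG03, DEN18, Lyu95].
3. The algebra $F$ is a finitely generated module over its central subalgebra $\mathscr O(H)$ [DL94].
4. The graded algebra $H^*(u,\mathbf C)$ is $\mathscr O(\mathcal N)$, with linear functions in degree $2$ [GK93].

The only one-dimensional $u$-module is the trivial one: on such a module $E_i=F_i=0$, so $K_i^2=K_i^\ell=1$. We fix a projective $P\in\mathsf C$ whose restriction to $u$ is a projective generator.

**1.2.3.** There are three DG categories in play:
$$\mathscr C=\mathrm{Rep}_q(\check G):=\mathrm{Ind}(D^b(\mathsf C)),\qquad \mathscr C^t:=D(\mathrm{Ind}\,\mathsf C),\qquad \mathscr C_1:=D(u).$$
Each is compactly generated by dualizable objects. For the last two, the generators are the finite-dimensional projectives.

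The categories $\mathscr C$ and $\mathscr C^t$ are $\mathrm{Rep}(H)$-modules in $\mathbb E_\Sigma$-algebras, and $\mathscr C^t\otimes_{\mathrm{Rep}(H)}\mathsf{Vect}\simeq\mathscr C_1$. The quotient functor $\Psi:\mathscr C\to\mathscr C^t$ respects these structures. It is $t$-exact, and it is an equivalence on objects bounded below. We also write $\Psi$ for the functors it induces on factorization homology.

### 1.3. Singular support

**1.3.1.** Let $X$ be a closed connected oriented surface of genus $g$, and $X^\circ$ the complement of an open disc. Put $Y:=H^{2g}$, and let $Y\to H$ be the boundary monodromy. Form the derived fiber products
$$Z:=Y\times_H1,\qquad \Omega:=1\times_H1.$$
Then $\mathrm{Loc}(X^\circ)=Y/H$ and $\mathrm{Loc}:=\mathrm{Loc}(X)=Z/H$. For $X=S^2$, we have $Z=\Omega$.

The group $\Omega$ acts on $Z$ by the map $a:Z\times\Omega\simeq Z\times_H1\to Y\times_H1=Z$. It likewise acts on $U=U'\times_YZ$ for any affine étale $U'\to Y$. For $K\in\mathrm{Coh}(\Omega)$ and $\mathscr F\in\mathrm{Coh}(U)$, we write $K\star\mathscr F:=a_*(\mathscr F\boxtimes K)$.

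**1.3.2.** We recall the definition of [AG15, §§5, 9]. The skyscraper at the point of $\Omega$ is the unit for $\star$, and its self-extensions form the algebra $S:=\mathrm{Sym}(\mathfrak h[-2])$. Koszul duality identifies $\mathrm{Coh}(\Omega)$ with perfect $S$-modules. The singular support of $K\in\mathrm{Coh}(\Omega)$ is the support in $\mathfrak h^*$ of the corresponding module.

Let $f_1,\dots,f_r$ be homogeneous generators of $S^H$, so their common zero locus is $\mathcal N$. An object $\mathscr F'\in\mathrm{IndCoh}(U)$ has *nilpotent singular support* if each $f_i$ acts locally nilpotently on $\mathrm{Ext}^*(\mathscr F,\mathscr F')$ for every coherent $\mathscr F$. On $\mathrm{Loc}$, the condition is imposed after pullback to $Z$.

Being invariant, the $f_i$ already act on objects of $\mathrm{IndCoh}(\mathrm{Loc})$. They have positive degree. Hence *a coherent complex on $\mathrm{Loc}$ whose self-extensions are bounded has nilpotent singular support.*

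**Lemma 1.3.3.** *Let $K\in\mathrm{Coh}(\Omega)$ have singular support $\mathcal N$. Let $\mathscr F\in\mathrm{Coh}(U)$ and $\mathscr F'\in\mathrm{IndCoh}_{\mathrm{Nilp}}(U)$. If $\mathrm{Hom}(K\star\mathscr F,\mathscr F')=0$, then $\mathrm{Hom}(\mathscr F,\mathscr F')=0$.*

*Proof.* Let $K_i$ be the Koszul complex on $f_1,\dots,f_i$, so that $K_0$ is the unit. Thick subcategories of perfect $S$-modules are determined by supports (the graded Hopkins–Neeman theorem, *cf.* [CI15]). Thus $K_r$ lies in the thick subcategory generated by $K$, and $\mathrm{Hom}(K_r\star\mathscr F,\mathscr F')=0$.

If $\mathrm{Hom}(K_i\star\mathscr F,\mathscr F')=0$, then $f_i$ acts invertibly on $\mathrm{Ext}^*(K_{i-1}\star\mathscr F,\mathscr F')$. It also acts locally nilpotently, so this group vanishes. We conclude by descending induction on $i$. ∎

**1.3.4.** *Twisting.* An *Azumaya algebra* $\mathscr E$ on $\mathrm{Loc}$ is an algebra which is a vector bundle and whose fibers are matrix algebras. Its splittings form a $\mathbb G_m$-gerbe $\mathscr G$, and $\mathscr E\simeq\mathscr V\otimes\mathscr V^*$ for a $\mathscr G$-twisted vector bundle $\mathscr V$.

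We indicate categories of twisted sheaves by the subscript $\mathscr G$. The functor $\mathscr F\mapsto\mathscr V^*\otimes\mathscr F$ identifies them with categories of right $\mathscr E$-modules. Coherence and singular support are étale local, and can be tested on $\mathscr V^*\otimes\mathscr F$. The category $\mathrm{IndCoh}(\mathrm{Loc})_{\mathscr G}$ is compactly generated by $\mathrm{Coh}(\mathrm{Loc})_{\mathscr G}$ (*cf.* [DG13]).

## 2. Local constructions

In this section, we study surfaces with boundary. We first show that their compact objects are exactly the coherent ones. We then turn to the small quantum group.

### 2.1. A finite resolution

**2.1.1.** The Drinfeld center of $\mathrm{Ind}\,\mathsf C$ is the category of $F$-modules in $\mathrm{Ind}\,\mathsf C$ (*cf.* [BV12]). The unit corresponds to $\mathbf 1$, on which $F$ acts by the counit. The left adjoint of the forgetful functor is $V\mapsto V\otimes F$. Consider the condition:

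> **(R)** The $F$-module $\mathbf 1$ has a finite resolution by direct summands of modules $V\otimes F$ with $V\in\mathsf C$.

For $\check G=\mathrm{SL}_2$, it holds at every $\zeta$. Indeed, [Bic13] constructs a resolution of length $3$ of the trivial Yetter–Drinfeld module over $\mathscr O_q(\mathrm{SL}_2)$ by free Yetter–Drinfeld modules on finite-dimensional comodules.

**Proposition 2.1.2.** *Condition (R) holds for all but finitely many $\zeta$.*

**2.1.3.** Put $R:=\mathbf C[t^{\pm1}]$ and $L:=\mathbf C(t)$, with quantum parameter $v=t^e$. The algebra $F$ has an $R$-free form $F_R$, which specializes to $F$ at $t=\zeta^{1/e}$ (*cf.* [Lus09]). Let $U_L$ be the quantized enveloping algebra over $L$, in its simply connected form. It has finite global dimension, since it has a filtration whose associated graded is a localized skew polynomial ring [DK90].

For simply connected $\check G$, we use two results (*cf.* [JL92, BR24]).

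1. The ring $F_R$ is Noetherian.
2. The Drinfeld map identifies $F_L$ with the ad-locally finite part of $U_L$, compatibly with counits. Moreover, $U_L$ is free over an Ore localization of this subalgebra.

For general $\check G$, the algebra $F_R$ is the degree zero part of the corresponding algebra for the simply connected cover, graded by a finite abelian group. The antipode axiom shows that this grading is strong, so the larger algebra is projective over $F_R$. Hence, for every $\check G$, the ring $F_R$ is Noetherian and $U_L$ is flat over $F_L$.

*Proof of Proposition 2.1.2.* We work with $F_R$-modules in integrable representations over $R$. If such a module is finitely generated and $R$-torsion-free, then it is generated by a subrepresentation $V$ which is finite free over $R$. Since $F_R$ is Noetherian, we obtain a resolution
$$\cdots\to V_1\otimes F_R\to V_0\otimes F_R\to R\to0$$
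with each $V_n$ finite free over $R$. Let $d\ge1$ bound the global dimension of $U_L$, and let $N$ be the image of $V_d\otimes F_R$ in $V_{d-1}\otimes F_R$.

The trivial $U_L$-module has a projective resolution of length $\le d$, and this is a flat resolution over $F_L$. So $N_L$ is flat over $F_L$. It is finitely presented, hence projective.

It follows that $\mathrm{Hom}_{F_L}(N_L,V_{d,L}\otimes F_L)\to\mathrm{Hom}_{F_L}(N_L,N_L)$ is surjective. This is a map of integrable representations, whose invariants are the equivariant homomorphisms. Integrable representations over $L$ are semisimple. Hence $V_d\otimes F_R\to N$ has an equivariant section over $L$.

As $N$ is finitely generated, the section is defined over $R[1/f]$ for some nonzero $f\in R$. All terms of the exact sequence
$$0\to N\to V_{d-1}\otimes F_R\to\cdots\to V_0\otimes F_R\to R\to0$$
are $R$-flat, so it stays exact after specialization. This proves (R) whenever $f(\zeta^{1/e})\neq0$. ∎

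### 2.2. Surfaces with boundary

**2.2.1.** Let $\mathscr D$ be $\mathscr C$ or $\mathscr C^t$, and put $\mathscr D^e:=\mathscr D\otimes\mathscr D^{\mathrm{rev}}$. The multiplication $\mu:\mathscr D^e\to\mathscr D$ preserves compact objects. Its right adjoint $\mu^R$ is thus continuous and $\mathscr D^e$-linear.

Since $\mathscr O_q$ is injective for either of its two actions, we have $\mathrm{Hom}(V\boxtimes W,\mathscr O_q)\simeq\mathrm{Hom}(V\otimes W,\mathbf 1)$. Hence $\mu^R(\mathbf 1)\simeq\mathscr O_q$. In particular, $\mu^R$ commutes with $\Psi$.

Let $\Sigma$ be a disc with $n$ bands attached. The next lemma is the DG form of a result of [BZBJ18].

**Lemma 2.2.2.** *The functor $\Gamma_\Sigma$ is continuous and conservative, and commutes with $\Psi$. We have $\Gamma_\Sigma\,\mathrm{ins}_\Sigma(V)\simeq V\otimes F^{\otimes n}$.*

*Proof.* By excision,
$$\int_\Sigma\mathscr D\simeq\mathscr D\otimes_{(\mathscr D^e)^{\otimes n}}\mathscr D^{\otimes n},\tag{2.1}$$
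and $\mathrm{ins}_\Sigma=\mathrm{id}\otimes\mu^{\otimes n}$. The image of this functor generates, and its right adjoint is $\mathrm{id}\otimes(\mu^R)^{\otimes n}$.

The monad is therefore the action of $\mathscr O_q^{\boxtimes n}$ through $2n$ boundary intervals of the disc. Each interval acts by a functor isomorphic to the tensor product. ∎

The same proof applies to $\mathscr C_1$, with $u^*$ in place of $\mathscr O_q$.

**2.2.3.** The monad in Lemma 2.2.2 is $t$-exact. So $\int_\Sigma\mathscr D$ has a $t$-structure for which $\Gamma_\Sigma$ is $t$-exact, and $\Psi$ is an equivalence on objects bounded below. The category $\int_\Sigma\mathscr C^t$ is the derived category of its heart.

The action of $\mathrm{QCoh}(\mathrm{Loc}(\Sigma))$ makes $\Gamma_\Sigma(M)$ a module over $\mathscr O(H^n)$. We call $M\in\int_\Sigma\mathscr C^t$ *coherent* if $\Gamma_\Sigma(M)$ is bounded, with cohomology finitely generated over $\mathscr O(H^n)$.

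By §1.2.2(3), the heart is locally Noetherian. Its Noetherian objects are the coherent ones, and they are the quotients of the $\mathrm{ins}_\Sigma(V)$ with $V\in\mathsf C$.

**Proposition 2.2.4.** *Assume (R). Then $\Psi$ identifies the compact objects of $\int_\Sigma\mathscr C$ with the coherent objects of $\int_\Sigma\mathscr C^t$.*

*Proof.* Take $\mathscr D=\mathscr C^t$. Evaluation at $\mathbf 1$ is a monadic functor $\mathrm{End}_{\mathscr D^e}(\mathscr D)\to\mathscr D$. Its left adjoint sends $V$ to $\mu_V\circ\mu^R$, where $\mu_V(a\boxtimes b)=a\otimes V\otimes b$. The monad is $t$-exact, and its modules in the heart form the Drinfeld center of $\mathrm{Ind}\,\mathsf C$.

Thus (R) implies that the identity lies in the thick subcategory of $\mathrm{End}_{\mathscr D^e}(\mathscr D)$ generated by the $\mu_V\circ\mu^R$, for $V\in\mathsf C$. Apply this to each of the $n$ bands in (2.1). We find that the identity functor of $\int_\Sigma\mathscr C^t$ lies in the thick subcategory generated by the functors
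$$M\mapsto\mathrm{ins}_\Sigma(V\otimes\Gamma_\Sigma M),\qquad V\in\mathsf C.\tag{2.2}$$

Let $\widetilde{\mathscr B}$ be the ind-completion of the category of coherent objects. Its bounded below part is identified with that of $\int_\Sigma\mathscr C^t$, compatibly with filtered colimits in the heart [Kra05].

The compact generators $\mathrm{ins}_\Sigma(V)$ of $\int_\Sigma\mathscr C$ lie in the heart. So $\Psi$ is fully faithful on compact objects, and embeds $\int_\Sigma\mathscr C$ in $\widetilde{\mathscr B}$ as a subcategory closed under colimits.

This subcategory contains $\mathrm{ins}_\Sigma(W)$ for every $W\in\mathrm{Ind}\,\mathsf C$, as $W$ is the union of its finite-dimensional submodules. By (2.2), it contains every object of the heart. Hence it is all of $\widetilde{\mathscr B}$. ∎

**2.2.5.** *Filling in a disc.* Let $\mathscr D$ be any of our three categories. The category $\int_{S^1\times\mathbf R}\mathscr D$ is monoidal under stacking of annuli. We denote it by $\mathscr H$, $\mathscr H^t$ or $\mathscr H_1$, respectively. Insertion along a radial strip is monoidal, so this category is generated by dualizable objects.

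The disc makes $\mathscr D$ both a left and a right module over it. We spell out the rest for $\mathscr D=\mathscr C$; the other cases are identical. Let $\pi:\mathscr H\to\mathscr C$ be the left action on $\mathbf 1$. Since $\pi\circ\mathrm{ins}\simeq\mathrm{id}$, the right adjoint $\pi^R$ is continuous and $\Gamma\circ\pi^R\simeq\mathrm{id}$. It follows that $\pi^R$ commutes with $\Psi$. Put
$$\delta:=\pi^R(\mathbf 1)\in\mathscr H.$$
Then $\Gamma(\delta)\simeq\mathbf 1$, so $\delta$ is a coherent object of the heart.

By excision, $\int_X\mathscr C\simeq\int_{X^\circ}\mathscr C\otimes_{\mathscr H}\mathscr C$. We obtain an adjunction
$$j^*:=\mathrm{id}\otimes\pi:\int_{X^\circ}\mathscr C\rightleftarrows\int_X\mathscr C:\mathrm{id}\otimes\pi^R=:j_*,$$
and $j_*j^*(M)\simeq M\cdot\delta$. The functor $\Gamma_X=\Gamma_{X^\circ}\circ j_*$ is continuous, conservative, and commutes with $\Psi$. Moreover,
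$$\Gamma_X\,\mathrm{ins}_X(W)\simeq\Gamma_{X^\circ}\big(\mathrm{ins}_{X^\circ}(W)\cdot\delta\big).\tag{2.3}$$
If $\delta$ is replaced by $\mathrm{ins}(V)$, the right-hand side becomes $W\otimes V\otimes F^{\otimes2g}$.

### 2.3. The small quantum group

**Lemma 2.3.1.** *The left and right actions on the disc give equivalences $\mathscr H_1\simeq\mathrm{End}(\mathscr C_1)$ and $\mathscr H_1^{\mathrm{rev}}\simeq\mathrm{End}(\mathscr C_1)$. Under either one, $\delta$ corresponds to the trivial $u$-bimodule $\mathbf C$.*

*Proof.* The two cases are mirror images. Identify $\mathrm{End}(\mathscr C_1)$ with the derived category of $u$-bimodules. The action sends $\mathrm{ins}(V)$ to the bimodule $V\otimes u$.

For $V=u$, these objects are compact generators of the two categories, and their endomorphism algebras are concentrated in degree $0$. So it suffices to prove the statement for abelian categories, where factorization homology is obtained by passing to hearts (*cf.* [CZ25, §2.3]). There it is the *cofactorizability* of $u\text{-mod}$. For finite braided tensor categories, this property is equivalent to factorizability [BJSS21].

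The right adjoint of $V\mapsto V\otimes u$ sends a bimodule to the same vector space with the adjoint action. Since $\Gamma(\delta)\simeq\mathbf 1$, the bimodule corresponding to $\delta$ is one-dimensional, hence trivial. ∎

**Lemma 2.3.2.**

1. *There is an equivalence $\int_{S^2}\mathscr C_1\simeq\mathsf{Vect}$ under which $\mathrm{ins}_{S^2}(V)\simeq\mathbf C\otimes_uV$.*
2. *There is an equivalence of $\mathscr H_1$-bimodules $\mathscr H_1\simeq\mathscr C_1\otimes\mathscr C_1$, under which $\pi^R$ is the functor $V\mapsto V\boxtimes\mathbf 1$.*

*Proof.* By (2.3) and Lemma 2.3.1, we have $\Gamma_{S^2}\,\mathrm{ins}_{S^2}(V)\simeq(\mathbf C\otimes_uV)\otimes\mathbf 1$. Hence
$$\mathrm{Hom}(\mathrm{ins}_{S^2}(u),\mathrm{ins}_{S^2}(V))\simeq\mathbf C\otimes_uV.$$
In particular, the compact generator $\mathrm{ins}_{S^2}(u)$ has endomorphism algebra $\mathbf C$. This proves (1).

By Lemma 2.3.1, $\mathscr H_1\simeq\mathscr C_1\otimes\mathscr C_1^\vee$ as a bimodule, where $\mathscr C_1^\vee$ is the category of right $u$-modules. The functor $\pi$ is $M\mapsto M\otimes_u\mathbf C$, so $\pi^R(V)\simeq V\boxtimes\mathbf C$.

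Tensoring with the right module $\mathscr C_1$ gives an equivalence of right modules
$$\mathscr C_1\simeq(\mathscr C_1\otimes_{\mathscr H_1}\mathscr C_1)\otimes\mathscr C_1^\vee\simeq\mathscr C_1^\vee,$$
where the second step is (1). It sends $\mathbf 1$ to the functional $V\mapsto\mathbf C\otimes_uV$, which is the trivial right module. This proves (2). ∎

**2.3.3.** For an $H$-local system $\sigma$ on a surface, let $\mathscr C_\sigma$ be the base change of $\mathscr C^t$ as in §1.1.3. A trivialization of $\sigma$ on an open subset identifies $\mathscr C_\sigma$ with $\mathscr C_1$ there. Write $\bar X$ for $X$ with the opposite orientation.

**Proposition 2.3.4.** *For every $\sigma$ on $X$, we have $\int_X\mathscr C_\sigma\otimes\int_{\bar X}\mathscr C_\sigma\simeq\mathsf{Vect}$.*

*Proof.* Let $\gamma$ be a simple closed curve on a closed surface $\Sigma$, along which a given local system is trivialized. Let $\Sigma'$ be obtained by replacing a neighborhood of $\gamma$ with two discs, and extend the local system over them.

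By excision, $\int_\Sigma$ and $\int_{\Sigma'}$ are obtained by tensoring $\int_{\Sigma\setminus\gamma}$ with the $\mathscr H_1$-bimodules $\mathscr H_1$ and $\mathscr C_1\otimes\mathscr C_1$, respectively. They are therefore equivalent, by Lemma 2.3.2(2).

Now let $\Sigma$ be the boundary of the handlebody $X^\circ\times[0,1]$, with the local system pulled back from $X^\circ$. Surgery along $\partial X^\circ\times\{1/2\}$ yields $X\sqcup\bar X$, with $\sigma$ on both components. The local system extends over the handlebody, so we may instead perform surgery along $2g$ meridians. This yields $S^2$, and we conclude by Lemma 2.3.2(1). ∎

## 3. Global constructions

In this section, we prove the Theorem and relate it to the conjecture (0.1). We put $\mathscr A:=\int_X\mathscr C$ and $\mathscr A^t:=\int_X\mathscr C^t$.

### 3.1. The quasi-coherent part

**3.1.1.** The object $\mathscr V:=\mathrm{ins}_X(P)\in\mathscr A^t$ is compact. It generates $\mathscr A^t$ as a $\mathrm{QCoh}(\mathrm{Loc})$-module, because the objects $P\otimes\mathrm{Fr}(V)$ generate $\mathscr C^t$. Since $\mathrm{QCoh}(\mathrm{Loc})$ is rigid, $\mathscr A^t$ is the category of right modules over the algebra
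$$\mathscr E:=\underline{\mathrm{End}}(\mathscr V)\in\mathrm{QCoh}(\mathrm{Loc}),$$
whose formation commutes with base change.

The map $Z\to\mathrm{Loc}$ is the $H$-torsor of trivializations at the base point. By adjunction, sections over $Z$ are given by an $\mathscr O(Y)$-linear isomorphism
$$\underline{\mathrm{Hom}}(\mathscr V,\mathscr F)(Z)\simeq\mathrm{Hom}_u(P,\Gamma_X\mathscr F),\qquad\mathscr F\in\mathscr A^t.\tag{3.1}$$

**Theorem 3.1.2.** *For every admissible $\zeta$, the algebra $\mathscr E$ is Azumaya. Hence $\mathscr A^t\simeq\mathrm{QCoh}(\mathrm{Loc})_{\mathscr G}$, where $\mathscr G$ is its gerbe of splittings.*

*Proof.* By §2.2.3, the object $\delta\in\mathscr H^t$ has a possibly infinite resolution by objects $\mathrm{ins}(V_n)$ with $V_n\in\mathsf C$. By (2.3) and (3.1), $\mathscr E(Z)$ is computed by a complex with the term
$$\mathrm{Hom}_u(P,P\otimes V_n\otimes F^{\otimes2g})$$
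in degree $-n$. These are finitely generated $\mathscr O(Y)$-modules. So $\mathscr E$ is connective, with coherent cohomology sheaves. The same holds for the corresponding algebra $\bar{\mathscr E}$ for $\bar X$.

Let $\sigma$ be a $\mathbf C$-point of $Z$. By (1.1) and Proposition 2.3.4, $\mathscr E_\sigma\otimes\bar{\mathscr E}_\sigma$ is the endomorphism algebra of a nonzero perfect complex of vector spaces. As the algebra is connective, this complex is concentrated in one degree. So $\mathscr E_\sigma\otimes\bar{\mathscr E}_\sigma$ is a matrix algebra. Therefore $\mathscr E_\sigma$ is concentrated in degree $0$, finite-dimensional and simple, that is, a matrix algebra.

Finally, a connective complex with coherent cohomology, whose derived fibers at closed points lie in degree $0$, is a vector bundle. ∎

### 3.2. Compact objects

**Proposition 3.2.1.** *Assume (R). The functor $\Psi:\mathscr A\to\mathscr A^t$ is fully faithful on compact objects. It sends them to coherent complexes with nilpotent singular support.*

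*Proof.* The compact objects of $\mathscr A$ are generated by the $\mathrm{ins}_X(T)$ with $T$ tilting. By Proposition 2.2.4 for the annulus, $\delta\in\mathscr H$ is compact. So it lies in the thick subcategory generated by the $\mathrm{ins}(T'')$ with $T''$ tilting.

Let $T'$ be tilting. By (2.3), the object $\Gamma_X\,\mathrm{ins}_X(T')\in\mathscr C$ lies in the thick subcategory generated by the modules
$$T'\otimes T''\otimes F^{\otimes2g}.\tag{3.2}$$
The same holds $\mathscr O(Y)$-linearly. This has three consequences.

First, $\Gamma_X\,\mathrm{ins}_X(T')$ is bounded. Hence
$$\mathrm{Hom}_{\mathscr A}(\mathrm{ins}_XT,\mathrm{ins}_XT')\simeq\mathrm{Hom}_{\mathscr C}(T,\Gamma_X\,\mathrm{ins}_XT')$$
is unchanged by $\Psi$. This proves full faithfulness.

Second, the modules (3.2) are finitely generated over $\mathscr O(Y)$. By (3.1), $\Psi$ sends compact objects to coherent complexes.

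Third, the modules (3.2) have good filtrations. By §1.2.2(1), the complex of morphisms between any two compact objects of $\mathscr A$ is bounded.

Now let $\mathscr F$ be the image of a compact object. So is $\mathscr E\otimes\mathscr F$, since $\mathscr E$ is a vector bundle on $\mathrm{Loc}$. Therefore
$$\mathrm{Hom}(\mathscr V^*\otimes\mathscr F,\mathscr V^*\otimes\mathscr F)\simeq\mathrm{Hom}(\mathscr F,\mathscr E\otimes\mathscr F)$$
is bounded. By §1.3.2, $\mathscr F$ has nilpotent singular support. ∎

**3.2.2.** Assume (R) from now on. By ind-extension, Proposition 3.2.1 yields a fully faithful $\mathrm{QCoh}(\mathrm{Loc})$-linear functor
$$\mathscr A\to\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc})_{\mathscr G}.\tag{3.3}$$
The next lemma supplies many objects in its image.

**Lemma 3.2.3.** *For every $\mathscr F\in\mathrm{Coh}(\mathrm{Loc})_{\mathscr G}\subset\mathscr A^t$, the object $j^*j_*\mathscr F$ is the image under $\Psi$ of a compact object of $\mathscr A$.*

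*Proof.* By (3.1), $\mathrm{Hom}_u(P,\Gamma_{X^\circ}j_*\mathscr F)$ is bounded, with cohomology finitely generated over $\mathscr O(Y)$. As $P$ is a projective generator for $u$, the object $j_*\mathscr F$ is coherent in the sense of §2.2.3.

By Proposition 2.2.4, $j_*\mathscr F\simeq\Psi(M)$ for a compact $M\in\int_{X^\circ}\mathscr C$. Then $j^*j_*\mathscr F\simeq\Psi(j^*M)$, and $j^*M$ is compact. ∎

### 3.3. Calculation of $\int_X\mathrm{Rep}_q(\check G)$

**3.3.1.** We first consider the sphere. Let $\mathscr S$ be the base change of $\int_{S^2}\mathscr C^t$ along $\Omega\to\Omega/H$. Since $\Omega$ has a single point, $\mathscr E$ splits over it. A splitting gives $\mathscr S\simeq\mathrm{QCoh}(\Omega)$. Let $K\in\mathrm{QCoh}(\Omega)$ be the image of $\mathrm{ins}_{S^2}(\mathbf 1)$.

**Lemma 3.3.2.** *The complex $K$ is coherent, and its singular support is $\mathcal N$.*

*Proof.* By Proposition 3.2.1 for $S^2$, the complex $K$ is coherent and its singular support is contained in $\mathcal N$.

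By Lemma 2.3.2(1), the fiber of $K$ at the point of $\Omega$ is $\mathbf C\otimes_u\mathbf C$, up to a shift. So the extensions from $K$ to the skyscraper form a finitely generated $S$-module with the same Hilbert series as $H^*(u,\mathbf C)$, up to a shift.

The support of this module is the singular support of $K$. By §1.2.2(4), it has dimension $\dim\mathcal N$. Since $\mathcal N$ is irreducible, it equals $\mathcal N$. ∎

**Proposition 3.3.3.** *There is a covering of $Z$ by affine étale charts $U=U'\times_YZ$, with splittings of $\mathscr E$, such that for all $\mathscr F\in\mathrm{Coh}(\mathrm{Loc})_{\mathscr G}$ we have, up to a shift,*
$$(j^*j_*\mathscr F)|_U\simeq K\star(\mathscr F|_U).$$

*Proof.* Denote by $\mathscr H_H$, $\mathscr B_Y$ and $\mathscr A_Z$ the base changes of $\mathscr H^t$, $\int_{X^\circ}\mathscr C^t$ and $\mathscr A^t$ to $H$, $Y$ and $Z$, respectively. Then $\mathscr H_H$ is an algebra in $\mathrm{QCoh}(H)$-modules. By (1.1), its fiber at $1\in H$ is $\mathscr H_1$. It acts on the disc $\mathscr C_1$ through this fiber, and
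$$\mathscr A_Z\simeq\mathscr B_Y\otimes_{\mathscr H_H}\mathscr C_1,\qquad\mathscr S\simeq\mathscr C_1\otimes_{\mathscr H_H}\mathscr C_1.$$

Let $i:Z\to Y$ be the inclusion, and put
$$\mathscr B_Z:=\mathrm{QCoh}(Z)\otimes_{\mathrm{QCoh}(Y)}\mathscr B_Y\simeq\mathscr B_Y\otimes_{\mathscr H_H}\mathscr H_1.$$
By Lemma 2.3.2(2), there is an equivalence
$$\Phi_0:\mathscr A_Z\otimes\mathscr C_1\simeq\mathscr B_Z$$
of right $\mathscr H_1$-modules in $\mathrm{QCoh}(Z)$-modules. The functor $\pi^R:\mathscr C_1\to\mathscr H_H$ is the composite of $V\mapsto V\boxtimes\mathbf 1\in\mathscr H_1$ with pushforward along $1\to H$. Hence
$$j_*\mathscr F\simeq i_*\Phi_0(\mathscr F\boxtimes\mathbf 1).$$

Apply $(-)\otimes_{\mathscr H_H}\mathscr C_1$ to the functors $\Phi_0$ and $i_*$. We obtain a commutative diagram
$$\begin{array}{ccccc}
\mathscr A_Z\otimes\mathscr C_1&\xrightarrow{\ \Phi_0\ }&\mathscr B_Z&\xrightarrow{\ i_*\ }&\mathscr B_Y\\
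\downarrow&&\downarrow&&\ \ \downarrow{\scriptstyle j^*}\\
\mathscr A_Z\otimes\mathscr S&\xrightarrow{\ \Phi\ }&a^*\mathscr A_Z&\xrightarrow{\ a_*\ }&\mathscr A_Z.
\end{array}$$
Here $a^*\mathscr A_Z=\mathrm{QCoh}(Z)\otimes_{\mathrm{QCoh}(Y)}\mathscr A_Z$ is the base change of $\mathscr A_Z$ along $a:Z\times_H1\to Y\times_H1$. The equivalence $\Phi$ is linear over
$$\mathrm{QCoh}(Z)\otimes_{\mathrm{QCoh}(H)}\mathsf{Vect}\simeq\mathrm{QCoh}(Z\times\Omega).$$
The left vertical arrow sends $\mathscr F\boxtimes\mathbf 1$ to $\mathscr F\boxtimes K$. Thus $j^*j_*\mathscr F\simeq a_*\Phi(\mathscr F\boxtimes K)$.

The whole diagram is $\mathrm{QCoh}(Y)$-linear. Restrict it along an étale map $U'\to Y$ such that $\mathscr E$ splits over $U$. Then $\Phi$ becomes a linear autoequivalence of $\mathrm{QCoh}(U\times\Omega)$, so it is the tensor product with a shifted line bundle. This line bundle becomes trivial after shrinking $U'$. ∎

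**Theorem 3.3.4.** *Assume (R). Then (3.3) is an equivalence:*
$$\int_X\mathrm{Rep}_q(\check G)\simeq\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc})_{\mathscr G}.$$

Together with §2.1.1 and Proposition 2.1.2, this proves the Theorem of the introduction.

*Proof.* The functor (3.3) is continuous and fully faithful. It remains to show that an object $\mathscr F'$ of the target which is right orthogonal to its image is zero.

Let $p:U\to\mathrm{Loc}$ be a chart as in Proposition 3.3.3. It is smooth and affine. The image of (3.3) is stable under tensoring with perfect complexes, and these generate $\mathrm{QCoh}(\mathrm{Loc})$. So $p_*p^*\mathscr F'\simeq p_*\mathscr O_U\otimes\mathscr F'$ is also right orthogonal to the image.

Let $\mathscr F\in\mathrm{Coh}(\mathrm{Loc})_{\mathscr G}$. By Proposition 3.3.3 and Lemma 3.2.3, we have, up to a shift,
$$\mathrm{Hom}(K\star p^*\mathscr F,p^*\mathscr F')\simeq\mathrm{Hom}(j^*j_*\mathscr F,p_*p^*\mathscr F')=0.$$
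Lemmas 3.3.2 and 1.3.3 give $\mathrm{Hom}(p^*\mathscr F,p^*\mathscr F')=0$.

The objects $p^*\mathscr F$ generate $\mathrm{IndCoh}(U)$, because $p$ is smooth and affine (*cf.* [Gai13, Proposition 4.5.3]). Hence $p^*\mathscr F'=0$. The charts cover $\mathrm{Loc}$, so $\mathscr F'=0$. ∎

### 3.4. The Ben-Zvi–Nadler conjecture for $G$

**3.4.1.** Let $X$ now be a smooth connected projective curve, and let $G$ be dual to $\check G$. Fix a theta characteristic. The Betti Langlands equivalence of [GLC] is a $\mathrm{QCoh}(\mathrm{Loc})$-linear equivalence
$$\mathrm{Shv}_{\mathscr N}(\mathrm{Bun}_G)\simeq\mathrm{IndCoh}_{\mathrm{Nilp}}(\mathrm{Loc}).$$
We have not used it so far.

**Corollary 3.4.2.** *Assume (R).*

1. *The category $\int_X\mathrm{Rep}_q(\check G)$ is equivalent to the category of $\mathscr E$-modules in $\mathrm{Shv}_{\mathscr N}(\mathrm{Bun}_G)$. Thus (0.1) holds at $q$ if and only if $\mathrm{Shv}_{\mathscr N,q}(\mathrm{Bun}_G)$ is equivalent to this category of modules.*
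2. *For $X=\mathbf P^1$, the gerbe $\mathscr G$ is trivial, and $\int_{\mathbf P^1}\mathrm{Rep}_q(\check G)\simeq\mathrm{Shv}_{\mathscr N}(\mathrm{Bun}_G(\mathbf P^1))$.*

*Proof.* Statement (1) follows from Theorem 3.3.4 and §1.3.4.

For (2), restrict $\mathrm{ins}_{S^2}(\mathbf 1)$ to $\mathsf BH\subset\Omega/H$. By Lemma 2.3.2(1), its top cohomology is a $\mathscr G$-twisted line bundle. So $\mathscr G$ is trivial over $\mathsf BH$. The obstructions to extending this trivialization along the Postnikov tower of $\Omega/H$ lie in the groups $H^{i+2}(\mathsf BH,\wedge^i\mathfrak h^*)$. These vanish because $H$ is reductive. ∎

**Remark 3.4.3.** Theorems 3.1.2 and 3.3.4 show that the choice of compact objects in $\mathrm{Rep}_q(\check G)$ matters in (0.1). If only projective modules are compact, factorization homology gives twisted quasi-coherent sheaves, as it does at $q=1$. If all finite-dimensional modules are compact, it gives the full category of Arinkin and Gaitsgory. The difference comes from the cohomology of the small quantum group.
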